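\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title{On Log-Log Collapse for the $L^2$-critical Boson Star Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study gravitational collapse for the boson star equation
\[
i\pr_tu=\sqrt{-\Delta+m^2}\,u-\big(|x|^{-1}*|u|^2\big)u\quad\text{in }\R^3 .
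\]
For every $m\ge0$ and every total mass above the Chandrasekhar mass $M$, we construct a finite-energy solution that blows up at the exact rate
\[
\|u(t)\|_{\dot H^{1/2}}^2\sim\frac{M}{2\pi}\,\frac{\log|\log|t||}{|t|}\quad\text{as }t\nearrow0 .
\]
The blowup profile is the ground state, and the collapsing mass is exactly $M$. The same dynamics occurs after any radial $H^2$ perturbation of the asymptotic profile. No spectral hypothesis is made.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

The mean-field dynamics of relativistic self-gravitating bosons \cite{ES} is governed by
\begin{equation}\label{BS}\tag{BS}
i\pr_tu=\sqrt{-\Delta+m^2}\,u-\big(|x|^{-1}*|u|^2\big)u,\qquad x\in\R^3,\ m\ge0 .
\end{equation}
This equation is locally well-posed in $H^{1/2}$, and it conserves mass and energy \cite{Le}. Solutions of mass less than $M=\|Q\|_{L^2}^2$ are global. Here $Q>0$ is the radial ground state of
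\begin{equation}\label{Q}
\sqrt{-\Delta}\,Q+Q=\big(|x|^{-1}*Q^2\big)Q ,
\end{equation}
and $M$ is the Chandrasekhar mass \cite{LY}. Fr\"ohlich and Lenzmann \cite{FL} showed that radial data in $C_c^\infty$ with negative energy collapse in finite time. Their virial argument does not describe the singularity.

Krieger, Lenzmann and Rapha\"el \cite{KLR1} put forward this description as the problem motivating their work. They treated the four-dimensional Hartree equation as a more symmetric model. Lenzmann and Lewin \cite{LL} then proved that a radial collapse concentrates a mass at least $M$ at the origin. They asked whether, near the critical mass, this mass equals $M$ and the profile is $Q$. Uniqueness and nondegeneracy of $Q$ were established recently by Chen, Guo, Wei and Yu \cite{CGWY}. We know of no earlier blowup solution of \eqref{BS} whose rate has been identified.

For the $L^2$-critical NLS, the log-log law was predicted in \cite{LPSS}, first realized by Perelman \cite{Pe}, and analyzed in depth by Merle and Rapha\"el \cite{MR1,MR2,MR3}. For half-wave equations with a local nonlinearity, minimal mass and Bourgain--Wang solutions are built in \cite{KLR2,GL,KKP1}. The work closest to ours is that of Kim, Kwon and Park \cite{KKP2}. They prove a log-log \emph{upper} bound for even negative energy solutions of the one-dimensional cubic half-wave equation near its ground state, using Park's computer-assisted spectral property \cite{Pa}. They conjecture that the bound is sharp. In the classical counterpart of \eqref{BS}, the relativistic Vlasov--Poisson system, stable collapse has the self-similar rate \cite{LMR}.

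There are two obstacles to a log-log theory for \eqref{BS}. First, the potential of $Q$ behaves like $M/|x|$, with $M$ above Kato's constant $2/\pi$. Such a potential binds infinitely many states, and no spectral property of Merle--Rapha\"el type is available. Second, the exact law requires a \emph{lower} bound on an exponentially small flux of mass. Since the dispersion is nonlocal, this does not follow from ODE uniqueness.

\subsection{Statement of Main Results}

Our first result is that log-log collapse occurs at every supercritical mass.

\begin{theorem}[Existence of log-log blowup solutions]\label{th1}
Let $m\ge0$ and $M_0>M$. There is a radial solution $u\in C([-T,0);H^{1/2}(\R^3))$ of \eqref{BS}, for some $T>0$, with $\|u(t)\|_{L^2}^2=M_0$ and the following behavior as $t\nearrow0$.
\begin{enumerate}
\item[(i)] There are $\gamma(t)\in\R$ and
\[
\lambda(t)=\frac{2\pi|t|}{\log|\log|t||+4\log\log|\log|t||+O(1)}
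\]
such that $e^{-i\gamma}\lambda^{3/2}u(t,\lambda\,\cdot)\to Q$ in $\dot H^{1/2}$. In particular,
\[
\|u(t)\|^2_{\dot H^{1/2}}\sim\frac M{2\pi}\frac{\log|\log|t||}{|t|}.
\]
\item[(ii)] There is $u^*\in L^2$ such that $u(t)-e^{i\gamma}\lambda^{-3/2}Q(\cdot/\lambda)\to u^*$ in $L^2$. Hence $|u(t)|^2\rightharpoonup M\delta_0+|u^*|^2$.
\item[(iii)] With the constant $c_Q>0$ defined in \eqref{cQ},
\[
\int_{|x|<R}|u^*|^2\sim\frac{4\pi^2c_Q}{(\log|\log R|)^2}\quad\text{as }R\to0 .
\]
\end{enumerate}
\end{theorem}

\noindent{\bf Comments on Theorem \ref{th1}}

1. {\it The law.} The parameter $w=|t|/\lambda$ solves $dw/d\tau\asymp w^4e^{-2\pi w}$, where $\tau=-\log|t|$. The right side measures the tunnelling of mass out of the core. Its lower bound is the nonvanishing of a Stokes constant, in the spirit of \cite{KS}. We derive it from the positivity of $Q$ and the bound $M\le6\pi/7$.

2. {\it Internal modes.} We need no information on the nonzero eigenvalues of the linearized operator. We build an approximate solution that is holomorphic in a sector of the $\tau$-plane, so these modes are excited only by a power of $|t|$. This use of analyticity goes back to averaging theory \cite{Ne}. The remaining error is removed from the blowup time, as in \cite{BW,KLR1}.

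\medskip
Our second result shows that the regime persists when the radiation is changed.

\begin{theorem}[Stability with respect to the asymptotic profile]\label{th2}
There is a radial $u_0^*\in L^2$ with the following property. For every $m\ge0$ and every radial $v\in H^2(\R^3)$, there is a radial solution $u\in C([-T,0);H^{1/2})$ of \eqref{BS}, for some $T>0$, that satisfies (i)--(iii) with $u^*=u_0^*+v$. The functions $\lambda$ and $\gamma$ do not depend on $m$ or $v$.
\end{theorem}

\noindent{\bf Comments on Theorem \ref{th2}}

1. {\it No vanishing conditions.} In contrast with \cite{BW,KLR1}, the perturbation $v$ need not be flat at the origin, nor small. The profiles obtained are dense in $L^2_{\rm rad}$.

2. {\it What is not proved.} We do not show that the regime is open in the \emph{initial} data, as it is for NLS. That appears to require damping of every internal mode, and it remains open.

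\subsection*{Outline and Notation}

Section \ref{s2} builds the approximate solution, and Section \ref{s3} proves both theorems. The linear theory and the inequality behind the Stokes constant are in Section \ref{s4}. The profiles are constructed in Section \ref{s5}.

All functions are radial. We set $\delta=1/100$, $D=\sqrt{-\Delta}$, $\Lambda=\frac32+x\cdot\nabla$, $S_af=a^{3/2}f(a\,\cdot)$, and
\[
X^\sigma=\dot H^\sigma\cap\dot H^2\ \ (0\le\sigma\le1),\qquad H^{s,\alpha}=\jp x^{-\alpha}H^s,
\]
\[
\cS=\{f:\Lambda^jf\in H^{s,2}\text{ for all }j,s\}.
\]
The spaces $X^\sigma$ increase with $\sigma$. A \emph{strip} is a set $\{\re w>w_0,\ |\im w|<\epsilon_0\}$ with $\epsilon_0\le\delta/10$. We shrink strips finitely many times without comment. We write $A\preceq B$ for $A\le C|w|^CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$. A quantity is \emph{negligible} if it is $O(|w|^{-n})$ for every $n$.

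\section{Existence of an approximate log-log solution}\label{s2}

In this section we use Proposition \ref{profile}, which is proved in Section \ref{s5}.

\subsection{Reformulation of the problem}

Let $\tau=-\log|t|$, $u=e^{i\gamma}S_{e^\tau}W_1$ and $d\gamma/d\tau=w(\tau)$. We treat $W_1$ and its conjugate as independent unknowns $W=(W_1,W_2)$. We call $W$ \emph{real} if $W_2=\overline{W_1}$, and we then identify it with $W_1$. All holomorphic constructions below commute with this conjugation, so they give real objects for real $w$ and $\tau$. Put
\[
J=\operatorname{diag}(i,-i),\qquad T(f,g,h)=\big(|x|^{-1}*(f_1g_2)\big)h,\qquad N(W)=T(W,W,W).
\]
Then \eqref{BS} becomes
\begin{gather}
\pr_\tau W=\cF_w(W)-J\big(\sqrt{D^2+m^2e^{-2\tau}}-D\big)W,\label{W}\\
\cF_w(W)=-\Lambda W-J\big((D+w)W-N(W)\big).\nonumber
\end{gather}

We use two trilinear estimates. If $\sigma_1,\sigma_2,\sigma_3>0$ and $s=\sigma_1+\sigma_2+\sigma_3\le1$, then
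\begin{equation}\label{tri}
\|T(f,g,h)\|_{\dot H^{s-1}\cap\dot H^2}\lesssim\|f\|_{X^{\sigma_1}}\|g\|_{X^{\sigma_2}}\|h\|_{X^{\sigma_3}} .
\end{equation}
The $\dot H^{s-1}$ bound follows from the Sobolev and Hardy--Littlewood--Sobolev inequalities. The $\dot H^2$ bound holds because the potential and its gradient are bounded and its Laplacian is $-4\pi f_1g_2$. Next,
\begin{equation}\label{tri2}
\|T(f,g,h)\|_{H^{1/2}}\lesssim\|f\|_{\dot H^{1/2}}\|g\|_{\dot H^{1/2}}\|h\|_{H^{1/2}},
\end{equation}
and the $H^{1/2}$ norm may be placed on any one factor. Indeed, a potential generated by two $\dot H^{1/2}$ functions lies in $L^\infty\cap\dot W^{1,3}$, so it multiplies $L^2$, $\dot H^1$ and $\dot H^{1/2}$. If one of the two functions is in $L^2$, the potential lies in $L^6$.

\begin{prop}\label{profile}
There is $Q_b\in C^\infty([0,1];\cS)$ with $Q_0=Q$ and $\|Q_b\|_{L^2}^2=M+c_Qb^2+O(b^3)$. On a strip there are holomorphic functions $P=P_w\in X^\delta$ and $\beta(w)$ with the following properties.
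\begin{enumerate}
\item[(i)] $\|P_w\|_{X^\delta}\preceq1$, and $P_w-S_wQ_{1/w}$ is negligible in $X^\delta$ for real $w$.
\item[(ii)] The error $E=\cF_w(P)-\beta\,\pr_wP$ satisfies $\|E\|_{X^\delta}\preceq|e^{-2\pi w}|^{13}$.
\item[(iii)] $|\beta(w)|\asymp|w^4e^{-2\pi w}|$, and $\beta>0$ for real $w$.
\item[(iv)] Let $\cL=\cF_w'(P_w)$, $K>0$ and $\delta\le\sigma\le0.9$. For
\begin{equation}\label{zrange}
|z|<K,\qquad \delta/2-\sigma<\re z<1/2,
\end{equation}
and $\re w$ large depending on $K$, there are operators $\cR(z,w):X^\sigma\to X^\sigma$ and $\ell(z,w):X^\sigma\to\mathbb C$. They are holomorphic, have norms $\preceq1$, and satisfy
\[
(z-\cL)\cR g=g+(\ell g)\,\pr_wP .
\]
\end{enumerate}
\end{prop}

Fix a real solution of $w'=\beta(w)$. By (iii), $\tau\asymp w^{-4}e^{2\pi w}$ for large $\tau$, that is,
\begin{equation}\label{law}
2\pi w(\tau)=\log\tau+4\log\log\tau+O(1).
\end{equation}
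On a disc of fixed radius about $w(\tau_*)$ we have $|\beta|\asymp1/\tau_*$. Hence $w$ extends holomorphically to $|\tau-\tau_*|\le c\tau_*$ for every large $\tau_*$. It therefore extends to a sector $|\arg\tau|\le\vartheta_0$, $|\tau|\gg1$, with values in a narrower strip. There
\[
|w|\asymp\log|\tau|,\qquad|\beta|\asymp|\tau|^{-1},\qquad\|E\|_{X^\delta}+\|\pr_wE\|_{X^\delta}\lesssim|\tau|^{-12}.
\]
From now on $w=w(\tau)$.

\subsection{The linear problem in a sector}

Let $0\le\alpha\le4/5$, $\sigma=\alpha+3\delta$ and $0<\vartheta\le\vartheta_0$. Let $\Sigma=\{|\arg(\tau-\tau_*)|\le\vartheta\}$ with $\tau_*$ large. Denote by $\mathcal H$ the space of continuous maps $g:\Sigma\to X^\sigma$ that are holomorphic in the interior and satisfy
\[
\|g\|_{\mathcal H}=\sup_\Sigma|\tau^{10}e^{\alpha\tau}|\,\|g(\tau)\|_{X^\sigma}<\infty .
\]

\begin{lemma}\label{sector}
There are linear maps $\cT$ and $\cE$ on $\mathcal H$ such that
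\[
(\pr_\tau-\cL)\cT g=g+\cE g+r,\qquad\|\cT g(\tau)\|_{X^\sigma}\preceq|\tau^{-8}e^{-\alpha\tau}|\,\|g\|_{\mathcal H},
\]
uniformly in $\tau_*$, and $\|\cE\|_{\mathcal H\to\mathcal H}\to0$ as $\tau_*\to\infty$. The remainder $r$ is holomorphic and satisfies
\[
\|r\|_{X^\sigma}=O\big(|\tau^{-10}e^{-(\alpha+\delta)\tau}|\big)\quad\text{for }\re\tau\ge2\tau_*,\ \ |\im\tau|\le\tfrac1{10}\tan\vartheta\,\re\tau .
\]
\end{lemma}

\begin{proof}
Let $\Gamma_\pm=\tau_*+e^{\pm i\vartheta}\R_+$ and $\nu_\pm=\mp ie^{\mp i\vartheta}/\sin\vartheta$, so that $\re\nu_\pm=-1$. For $\tau\in\Sigma$ and $\tau'\in\Gamma_\pm$,
\[
\re\nu_\pm(\tau-\tau')\le-d(\tau),\qquad d(\tau)=\re\tau-\tau_*-|\im\tau|\cot\vartheta\ge0 .
\]
Take a smooth $\chi$ equal to $1$ on $[0,\frac32\delta]$ and to $0$ on $[2\delta,\infty)$. Let $a(z,w)$ be holomorphic on \eqref{zrange}, with $K$ large and $\|a\|\preceq1$. Define
\[
\Op(a)g(\tau)=\sum_\pm\frac{\mp1}{2\pi i}\int_{\Gamma_\pm}\int_0^\infty e^{z(\tau-\tau')}\chi(s)\,a(z,w(\tau))\,g(\tau')\,\nu_\pm\,ds\,d\tau',
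\]
where $z=-\alpha+s\nu_\pm$. If $a=1$ and $\chi$ is replaced by $1$, this is Cauchy's formula for $e^{\alpha\tau}g$. Hence $r=\Op(1)g-g$ is $O(|e^{-\alpha\tau}|e^{-3\delta d/2})$ where $d\ge1$. In the smaller sector $d\ge0.9\re\tau-\tau_*$, which gives the bound on $r$.

We claim that
\begin{equation}\label{Op}
\|\Op(a)g(\tau)\|\preceq|\tau^{-10}e^{-\alpha\tau}|\,\|g\|_{\mathcal H}.
\end{equation}
Factor out $e^{-\alpha(\tau-\tau')}$ and integrate by parts in $s$. The kernel is $\preceq\jp{\tau-\tau'}^{-1}$, which suffices on $\re\tau'\ge\frac12\re\tau$. On the rest of $\pr\Sigma$ the kernel equals
\[
\sum_{j=0}^{10}\frac{\pr_z^ja(-\alpha,w)}{(\tau'-\tau)^{j+1}}
\]
up to an error $\preceq|\tau|^{-11}$. This rational function is the same on both edges. So we may move its integral to the segment $\re\tau'=\frac12\re\tau$, and \eqref{Op} follows.

By Proposition \ref{profile}(iv), with $\kappa=\Op(\ell)g$,
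\[
(\pr_\tau-\cL)\Op(\cR)g=g+r+\kappa\,\pr_wP+\beta\,\Op(\pr_w\cR)g .
\]
Gauge invariance, and differentiation of (ii) in $w$, give
\[
(\pr_\tau-\cL)JP=-JE,\qquad(\pr_\tau-\cL)\pr_wP=-JP-\beta'(w)\pr_wP-\pr_wE .
\]
Integrating along horizontal lines, put
\[
c_2=\beta\int_\tau^\infty\frac\kappa\beta,\qquad c_1=-\int_\tau^\infty c_2,\qquad\cT g=\Op(\cR)g+c_1JP+c_2\,\pr_wP .
\]
Then $\kappa\,\pr_wP$ cancels, and $\cE g=\beta\Op(\pr_w\cR)g-c_1JE-c_2\pr_wE$. The stated bounds follow from \eqref{Op} and $|\beta|\asymp|\tau|^{-1}$.
\end{proof}

\subsection{Setting up the Iteration Scheme}

Let $\sigma_j=(j+3)\delta$ and $\mathcal D=\pr_\tau+\Lambda+J(D+w)$. On successively smaller sectors we construct $Y_0=P+y_0$ and $Y_1,\dots,Y_{80}$ such that
\begin{equation}\label{iter}
\mathcal D(Y_0+\dots+Y_j)=JN_j+r_j,\qquad N_j=\sum_{i+k+l\le j}T(Y_i,Y_k,Y_l),
\end{equation}
with
\begin{gather*}
\|y_0\|_{X^{\sigma_0}}\preceq|\tau|^{-8},\qquad\|Y_j\|_{X^{\sigma_j}}\preceq|\tau^{-8}e^{-j\delta\tau}|\quad(j\ge1),\\
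\|r_j\|_{X^{\sigma_j}}\lesssim|\tau^{-10}e^{-(j+1)\delta\tau}| .
\end{gather*}

For $j=0$, use Lemma \ref{sector} with $\alpha=0$. Put $y_0=\cT g$ and solve
\[
g+\cE g=E+J\big(N(P+y_0)-N(P)-N'(P)y_0\big).
\]
By \eqref{tri} the nonlinear term is $\preceq|\tau|^{-16}$. So this is a contraction in the unit ball of $\mathcal H$ when $\tau_*$ is large.

For $j\ge1$, use the lemma with $\alpha=j\delta$, in a sector where the bound on $r_{j-1}$ holds. Put $Y_j=\cT g$ and solve the affine equation
\[
g+\cE g=J\big(N_j-N_{j-1}-N'(P)Y_j\big)-r_{j-1}.
\]
Each trilinear term on the right has exponent sum at most $(j+9)\delta<1$. Each contains at least two factors from $y_0,Y_1,\dots,Y_j$, so it is $\preceq|\tau^{-16}e^{-j\delta\tau}|$. This is again a contraction.

Now restrict to real $\tau\ge\tau_1$. The propagator of $\mathcal D$ has norm at most $e^{-\sigma(\tau-\tau')}$ on $X^\sigma$, and $\sigma_{80}>81\delta$. Hence the solution of $\mathcal DY_{81}=-r_{80}$, $Y_{81}(\tau_1)=0$, is $O(e^{-81\delta\tau})$ in $X^{\sigma_{81}}$. We arrive at
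\begin{equation}\label{sumY}
\mathcal D\sum_{j=0}^{81}Y_j=JN_{80},\qquad\|Y_j\|_{X^{\sigma_j}}\preceq e^{-j\delta\tau}.
\end{equation}

\subsection{Control of the nonlinear term}

The $Y_j$ need not have finite mass. Let $\cC=\mathbf 1_{[1,\infty)}(e^\tau D)$. In the original variables this is a fixed Fourier multiplier, so it commutes with $\mathcal D$. Let $W^v$ be the free wave $e^{-itD}v$ written in the new variables, and set
\[
W^a=\sum_{j=0}^{81}\cC Y_j+W^v .
\]

\begin{prop}\label{approx}
The function $W^a$ takes values in $H^2$ and solves \eqref{W} up to an error that is $O(e^{-4\tau/5})$ in $H^2$. The difference $W^a-S_wQ_{1/w}$ is negligible in $\dot H^{1/2}$.
\end{prop}

\begin{proof}
By \eqref{sumY}, each of the following functions has $X^\sigma$ norm $\preceq e^{(3\delta-\sigma)\tau}$:
\[
\cC Y_j\ \ (0\le\sigma\le\sigma_j),\qquad(1-\cC)Y_j\ \ (\sigma_j\le\sigma\le1),\qquad W^v\ \ (0\le\sigma\le1).
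\]
Together with $\|y_0\|_{X^{\sigma_0}}\preceq\tau^{-8}$ and Proposition \ref{profile}(i), this gives the last assertion. It also shows that the term containing $m$ is $\preceq e^{(3\delta-1)\tau}$ in $H^2$.

It remains to estimate $N(W^a)-\cC N_{80}$. By \eqref{tri}, a trilinear term in the above functions is $\preceq e^{(9\delta-s)\tau}$ in $H^2$ if it admits exponents with sum $s\le1$. There are three kinds of terms.
\begin{itemize}
\item For $T(\cC Y_i,\cC Y_k,\cC Y_l)$ with $i+k+l\ge81$, we can take $s=90\delta$.
\item For the terms containing $W^v$, and for those of $N_{80}$ in which a factor is replaced by $(1-\cC)Y_j$, we can take $s=1$.
\item For $(1-\cC)N_{80}$, the $\dot H^{s-1}$ part of \eqref{tri} gives an extra factor $e^{(s-1)\tau}$.
\end{itemize}
All of these are $\preceq e^{-0.81\tau}$.
\end{proof}

\section{Exact solutions and stability of the log-log regime}\label{s3}

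The next lemma is proved in Section \ref{back}.

\begin{lemma}\label{backward}
Let $\tau_1$ be large. Let $\mathcal Z$ be the space of continuous real $f$ on $[\tau_1,\infty)$ with $\|f\|_{\mathcal Z}=\sup e^{3\tau/4}\|f(\tau)\|_{H^{1/2}}<\infty$. There is a linear map $f\mapsto\epsilon$ on $\mathcal Z$ such that, uniformly in $\tau_1$,
\[
\pr_\tau\epsilon=\cF'_w(S_wQ_{1/w})\epsilon+f,\qquad\|\epsilon(\tau)\|_{H^{1/2}}\preceq e^{-3\tau/4}\|f\|_{\mathcal Z}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th2}]
Put $W=W^a+\epsilon$ in \eqref{W}. This gives the equation of Lemma \ref{backward} with a source $f(\epsilon)$. By Proposition \ref{approx}, $f(0)=O(e^{-4\tau/5})$. By the same proposition and \eqref{tri2}, the Lipschitz constant of $f$ on $\{\|\epsilon\|_{H^{1/2}}\le e^{-\tau/2}\}$ is negligible. For large $\tau_1$, a contraction in the unit ball of $\mathcal Z$ yields a solution with $\|\epsilon\|_{H^{1/2}}\preceq e^{-3\tau/4}$.

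We obtain a solution $u\in C([-T,0);H^{1/2})$ of \eqref{BS} for which $W-S_wQ_{1/w}$ is negligible in $\dot H^{1/2}$. Set $\lambda=|t|/w$. Then (i) follows from \eqref{law} and $\|Q\|^2_{\dot H^{1/2}}=M$.

We recall two facts from \cite[Theorem 2 and Lemma 1]{LL}. A radial blowup solution converges to some $u^*\in L^2$ strongly in $L^2(|x|\ge R)$ for every $R>0$. Moreover $|\frac d{dt}\int\chi|u|^2|\lesssim\|\nabla\chi\|_{L^\infty}$. Since $\epsilon\to0$ in $L^2$ and $\sum\cC Y_j$ does not depend on $m$ or $v$, we have $u^*=u_0^*+v$ with a fixed $u_0^*$.

Let $\chi_R$ be a smooth cutoff to $|x|\lesssim R$, and take $R=w^4|t|$. Between the times $t$ and $0$, the quantity $\int\chi_R|u|^2$ changes by $O(w^{-4})$. At time $t$ it equals $\|Q_{1/w}\|_{L^2}^2+O(w^{-4})$, by the embedding $\dot H^{1/2}\subset L^3$. Thus
\[
\|u\|_{L^2}^2-\|u^*\|_{L^2}^2+\int\chi_R|u^*|^2=M+c_Qw^{-2}+O(w^{-3}),\qquad2\pi w\sim\log|\log R| .
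\]
This proves $\|u\|_{L^2}^2=M+\|u^*\|_{L^2}^2$ and (iii).

Finally, $u-e^{i\gamma}S_{1/\lambda}Q$ converges weakly to $u^*$. By (i) and $Q\in L^{3/2}$, its squared norm tends to $\|u\|_{L^2}^2-M=\|u^*\|_{L^2}^2$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
As $v$ ranges over $H^2_{\rm rad}$, the norm $\|u_0^*+v\|_{L^2}$ takes every positive value. Choose $v$ with $\|u_0^*+v\|_{L^2}^2=M_0-M$.
\end{proof}

\section{Ground States and Spectral Properties}\label{s4}

The ground state is an optimizer of the sharp inequality
\begin{equation}\label{GN}
\int\big(|x|^{-1}*|f|^2\big)|f|^2\le\frac2M\|f\|_{L^2}^2\|f\|_{\dot H^{1/2}}^2 ;
\end{equation}
see \cite{LY,CGWY}. Let $V=|x|^{-1}*Q^2$, $L_-=D+1-V$ and $L_+=L_--2Q\,|x|^{-1}*(Q\,\cdot)$. Then $L_-\ge0$. Since $Q$ minimizes the massless energy at mass $M$, also $L_+\ge0$ on $Q^\perp$. We use the following theorem of \cite{CGWY}: \emph{the positive radial ground state is unique, $\ker L_-=\R Q$, and $\ker L_+=\operatorname{span}\{\pr_{x_j}Q\}$.} In particular, $L_+$ has no radial kernel.

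The low frequency part of the kernel of $(D+1)^{-1}$ is $O(\jp x^{-4})$. So $(D+1)^{-1}$ maps $H^{s,\alpha}$ to $H^{s+1,\alpha}$ for $|\alpha|\le2$. By Newton's theorem, $T$ with two entries in $\cS$ maps $H^{s,\alpha}$ to $H^{s,\alpha+1}$ for $-2\le\alpha\le1$. It is compact from $H^{s+1,\alpha}$ to $H^{s,\alpha}$ for $|\alpha|\le2$. Thus $L_\pm:H^{s+1,\alpha}\to H^{s,\alpha}$ are Fredholm of index zero, with kernels independent of $s$ and $\alpha$.

If $f,g,h\in\bigcap_sH^{s,2}$, the same holds for $\Lambda T(f,g,h)$. Since $[D,\Lambda]=D$, induction shows that $Q\in\cS$, and that $T$ and the inverses of $L_\pm$ preserve $\cS$. We define
\begin{equation}\label{cQ}
c_Q=(\Lambda Q,L_-^{-1}\Lambda Q)>0 .
\end{equation}

\subsection{The formal profile and the root modes}

Expansions in $b$ of the following kind appear in \cite{KLR2,KKP2}. On real vectors let $\Omega(f,g)=\im\int\bar fg$, and extend $\Omega$ bilinearly. We have $\cF_w(S_wf)=wS_w\mathcal G_{1/w}(f)$, where
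\[
\mathcal G_b(f)=-b\Lambda f-i\big((D+1)f-N(f)\big).
\]
Let $L(f_1+if_2)=L_+f_1+iL_-f_2$. The range of $\cK_0=\mathcal G_0'(Q)=-iL$ on $\cS$ is $\{g:\Omega(g,iQ)=0\}$. We write $\equiv$ for equality modulo $O(b^\infty)$.

Since $\Omega(\mathcal G_b(f),if)=0$ for all $f$, the leading coefficient of the residual of any truncated series lies in this range. Hence $\mathcal G_b(Q_b)\equiv0$ can be solved order by order, starting with $Q+ibL_-^{-1}\Lambda Q$. Borel's lemma gives $Q_b\in C^\infty([0,1];\cS)$.

The operator $\cK_b=\mathcal G_b'(Q_b)$ is antisymmetric for $\Omega$. Put $\xi_b=iQ_b+b\Lambda Q_b$. Differentiation in the phase, in the scale and in $b$ gives
\[
\cK_b\,iQ_b\equiv0,\qquad\cK_b\Lambda Q_b\equiv\xi_b,\qquad\cK_b\xi_b\equiv b\xi_b,\qquad\cK_b\pr_bQ_b\equiv\Lambda Q_b .
\]
Therefore $\Omega(\pr_bQ_b,\xi_b)\equiv-\Omega(\Lambda Q_b,\Lambda Q_b)=0$. This identity has two consequences. First,
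\[
\|Q_b\|_{L^2}^2=M+c_Qb^2+O(b^3).
\]
Second, $(\cK_b+b)\rho-\pr_bQ_b$ is $\Omega$-orthogonal to $\xi_b$, modulo $O(b^\infty)$, for every $\rho$. So we can solve $(\cK_b+b)\rho_b\equiv\pr_bQ_b$ order by order as well.

At $b=0$, the Gram matrix of $\Omega$ on
\begin{equation}\label{four}
iQ_b,\quad\Lambda Q_b,\quad\pr_bQ_b,\quad\rho_b
\end{equation}
is antitriangular, with antidiagonal entries $\pm c_Q$. Let $\Pi_0$ be the $\Omega$-orthogonal projection onto their span at $b=0$. It commutes with $\cK_0$, and its range contains $\ker\cK_0$. Hence
\begin{equation}\label{ell}
\Pi_0-\cK_0:H^{s+1,\alpha}\to H^{s,\alpha}\ \text{ is invertible for }|\alpha|\le2 .
\end{equation}
For real $f\in\ker\Pi_0$ we have $\re f\perp Q$, so $(Lf,f)\ge0$. Since $L_+\Lambda Q=-Q$, equality forces $f\in\operatorname{span}\{iQ,\Lambda Q\}$, that is, $f=0$. As $L-D-1$ is a compact form,
\begin{equation}\label{coer}
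(Lf,f)\gtrsim\|f\|_{H^{1/2}}^2\quad\text{for real }f\in\ker\Pi_0 .
\end{equation}

We now pass to complex $w$. Take an even real $\varphi$ with $\hat\varphi\in C_c^\infty$ and $\hat\varphi=1$ near $0$. For $f_b\in C^\infty([0,1];\cS)$ put
\[
f_w^\sharp=\int_1^\infty\varphi(w-a)\,S_af_{1/a}\,da .
\]
This function is holomorphic. Since the moments of $\varphi$ vanish, $f_w^\sharp-S_wf_{1/w}$ is negligible for real $w$. On a strip, $S_{\re w}^{-1}f^\sharp_w=f_0+O(|w|^{-1})$ in $\cS$. Negligible bounds and asymptotic expansions in $1/w$ pass from the real axis to a narrower strip. This is the two-constants theorem, applied to polynomially bounded holomorphic functions.

Let $P^0=Q_w^\sharp$ and $\cL^0=\cF_w'(P^0)$. Let $\Pi$ be the $\Omega$-orthogonal projection onto the span of the extensions of \eqref{four}. Then $\cF_w(P^0)$ and $[\Pi,\cL^0]$ are negligible. After a triangular change of basis with coefficients polynomial in $w^{\pm1}$, the range of $\Pi$ has a basis $e_1,\dots,e_4$ for which, up to negligible terms,
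\begin{gather}
e_1=JP^0,\qquad e_2=\pr_wP^0,\nonumber\\
\cL^0e_1=0,\quad\cL^0e_2=e_1,\quad\cL^0e_3=e_3,\quad\cL^0e_4=-e_4 .\label{B}
\end{gather}
The pairings $\Omega(e_3,e_1)$ and $\Omega(e_4,e_1)$ are negligible, and
\begin{equation}\label{pair}
\Omega(P^0,e_1)=M+o(1),\qquad\Omega(e_2,e_1)=-(c_Q+o(1))w^{-3}.
\end{equation}

\subsection{The resolvent at low frequencies}

\begin{lemma}\label{res}
Let $P$ and $Z$ be holomorphic on a strip, with $P-P^0$ and $Z-e_2$ negligible in $X^\delta$. Then Proposition \ref{profile}(iv) holds for $\cL=\cF'_w(P)$, with $Z$ in place of $\pr_wP$. At $z=0$ one may also take $Z=P^0$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We invert $\mathcal A=z-\cL^0+w\Pi$ on $X^1$. Let $b=1/\re w$. After conjugation by $S_{1/b}$ and multiplication by $b$, this operator becomes
\[
\mathcal A_b=\Pi_0-\cK_0+b(\Lambda+\zeta+\mathcal B),\qquad\zeta=z+iJ\im w .
\]
Here $\mathcal B:H^{s,\alpha}\to H^{s,\alpha+1}$ is uniformly bounded for $\alpha=-1,-2$. Suppose that $\mathcal A_by=g$ with $y,g\in X^1$. By \eqref{ell} and Hardy's inequality,
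\begin{gather*}
\|y\|_{H^{2,-1}}\lesssim\|g\|_{X^1}+b\|y\|_{X^1},\\
\|y\|_{H^{2,-2}}\lesssim\|g\|_{X^1}+b\|y\|_{H^{2,-1}}\lesssim\|g\|_{X^1}+b^2\|y\|_{X^1}.
\end{gather*}
Now take the real part of the $X^1$ inner product of the equation with $y$. We have $\re(\Lambda y,y)_{\dot H^s}=s\|y\|^2_{\dot H^s}$ and $\re\zeta\ge-0.9$. The potential $V$ contributes only through its derivatives, which are $O(\jp x^{-2})$. Thus
\[
b\|y\|_{X^1}\lesssim\|g\|_{X^1}+\|y\|_{H^{2,-2}}+b\|y\|_{H^{2,-1}}\lesssim\|g\|_{X^1}+b^2\|y\|_{X^1},
\]
and so $\|y\|_{X^1}\lesssim b^{-1}\|g\|_{X^1}$.

The same bound holds with $s\mathcal B$ in place of $\mathcal B$, for $0\le s\le1$. At $s=0$ the operator is a compact perturbation of a strictly accretive maximal operator. Indeed $\Pi_0$, the exchange term and the symmetric part of $JV$ are compact on $X^1$. By the Fredholm alternative and continuity in $s$, $\mathcal A_b$ is invertible.

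\emph{Step 2.} The free operator $z+\Lambda+J(D+w)$ has a bounded inverse on $X^\sigma$, because $\re z+\sigma-|\im w|\ge\delta/3$. The rest of $\mathcal A$ maps $X^1$ to $H^2$. Hence $\|\mathcal A^{-1}\|_{X^\sigma\to X^\sigma}\preceq1$.

\emph{Step 3.} Let $g_j$ and $Z_j$ be the coordinates of $\Pi g$ and $\Pi Z$. In both cases $|Z_2+zZ_1|^{-1}\preceq1$; in the second case this follows from \eqref{pair}. Put
\[
c=-\frac{g_2+zg_1}{Z_2+zZ_1},\qquad G=g+cZ,
\]
\[
y=\mathcal A^{-1}(1-\Pi)G-G_1e_2+\frac{G_3}{z-1}e_3+\frac{G_4}{z+1}e_4 .
\]
Since $[\Pi,\cL^0]$ is negligible, so is $\Pi\mathcal A^{-1}(1-\Pi)$. By \eqref{tri}, $\cL-\cL^0$ is negligible on $X^\sigma$. So \eqref{B} gives $(z-\cL)y=g+cZ$ up to a negligible operator applied to $g$. A Neumann series removes this error.
\end{proof}

\subsection{The backward flow}\label{back}

The following argument adapts the mixed energy-virial functionals of \cite{RS,KLR2}.

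\begin{proof}[Proof of Lemma \ref{backward}]
Fix a large real $w=1/b$ and let $\cL^\perp=(1-\Pi)\cL^0(1-\Pi)$. We first show that
\begin{equation}\label{group}
\|e^{-s\cL^\perp}\|_{H^{1/2}\to H^{1/2}}\preceq e^{3s/5},\qquad s\ge0 .
\end{equation}
On $\ker\Pi$, after conjugation by $S_w$, the flow is $\pr_\tau\eta=-iwL_b\eta-\Lambda\eta$ up to a negligible bounded operator. Here $L_b=D+1-N'(Q_b)$. Let $A=-i\Lambda$, and for small $\theta>0$ let
\[
\Lambda_\theta=\frac i\theta\arctan(\theta A)=\int_0^\infty e^{-s}\,\frac{e^{s\theta\Lambda}-e^{-s\theta\Lambda}}{2s\theta}\,ds .
\]
This operator is bounded on $H^{1/2}$. With the real inner product, define
\[
\mathcal J=(L_b\eta,\eta)+b(-i\Lambda_\theta\eta,\eta).
\]
By \eqref{coer}, $\mathcal J\asymp\|\eta\|^2_{H^{1/2}}$ when $b$ is small depending on $\theta$. Up to negligible terms,
\[
\pr_\tau\mathcal J=-\big([L_b,\Lambda-\Lambda_\theta]\eta,\eta\big).
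\]
From $[D,e^{s\Lambda}]=2\sinh(s/2)D^{1/2}e^{s\Lambda}D^{1/2}$ we obtain
\[
[D,\Lambda-\Lambda_\theta]=D^{1/2}\big(\chi_\theta^2+O(\theta^2)\big)D^{1/2},\qquad\chi_\theta^2=\frac{\theta^2A^2}{1+\theta^2A^2}.
\]
The form $[N'(Q),\Lambda]$ is compact on $H^{1/2}$. The form $[N'(Q),\Lambda_\theta]$ is an average of its products with dilations on both sides, so it converges to it in norm as $\theta\to0$.

We claim that $\|\chi_\theta D^{1/2}\eta\|^2_{L^2}\le1.1(L\eta,\eta)$ on $\ker\Pi_0$ for small $\theta$. To see this, let $\theta_n\to0$ and $\eta_n\rightharpoonup\eta$ in $\ker\Pi_0$ with $(L\eta_n,\eta_n)=1$. Since $\chi_{\theta_n}\to0$ strongly,
\[
\limsup\|\chi_{\theta_n}D^{1/2}\eta_n\|_{L^2}^2\le\limsup\|D^{1/2}(\eta_n-\eta)\|_{L^2}^2\le1-(L\eta,\eta)\le1 .
\]
The claim follows. Choosing first $\theta$ and then $b$ small, we get $\pr_\tau\mathcal J\ge-\frac65\mathcal J$. This proves \eqref{group}.

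Let $B$ be the exact matrix \eqref{B} on the range of $\Pi$, and let $\Pi_4$ be its spectral projection onto $e_4$. With all operators evaluated at $w(\tau)$, define
\begin{align*}
\epsilon(\tau)={}&-\int_0^\infty\Big(e^{-s\cL^\perp}(1-\Pi)+e^{-sB}(\Pi-\Pi_4)\Big)f(\tau+s)\,ds\\
&+\int_{\tau_1}^\tau e^{-(\tau-s)}\Pi_4f(s)\,ds .
\end{align*}
Since $3/5<3/4<1$, this has the required size. By Duhamel's formula, $\|\pr_we^{-s\cL^\perp}\|\preceq se^{3s/5}$, and $w'(\tau)$ is negligible. So $\epsilon$ solves the equation up to an error of size $\|f\|_{\mathcal Z}e^{-3\tau/4}$ times a negligible factor. A Neumann series in $\mathcal Z$ finishes the proof.
\end{proof}

\subsection{A nonvanishing property of $Q$}

For $f=(1+|x|^2)^{-2}$ one has $\hat f\propto e^{-|\xi|}$ and $\widehat{f^2}\propto(1+|\xi|+|\xi|^2/3)e^{-|\xi|}$. This test function is also used in \cite{CGWY}. Inserting it into \eqref{GN} gives $\frac7{2\pi}\le\frac3M$, that is,
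\begin{equation}\label{Mbound}
M\le6\pi/7<2.693 .
\end{equation}
Write $rQ(r)=\int_0^\infty f_Q(k)\sin kr\,dk$. Let $\nu$ be the probability measure proportional to $VQr^2dr$. By \eqref{Q}, for some $a>0$,
\[
f_Q(k)=\frac{aH(k)}{1+k},\qquad H(k)=\int\frac{\sin kr}r\,d\nu(r).
\]
Since $\int VQ=\int Q$ and $rV\le M$, we have $\int r\,d\nu\le M$. Put $G(k)=kH(k)/(1+k)$.

\begin{lemma}\label{stokes}
We have $\int_0^k|G'|\le k^2/(1+k)$ and $4\pi a^2\le86$. Moreover
\[
\Big|\int_0^1(1-k)^{iM}G'(k)\,dk\Big|\ge0.005 .
\]
\end{lemma}

\begin{proof}
The first bound follows from $|H|\le k$ and $|H'|\le1$.

Since $\sin x/x\ge1-x/\pi$ for $x\ge0$, we have $H\ge k(1-6k/7)$. The weight $k^2(1-6k/7)^2$ on $[0,1]$ has mass $38/735$ and barycenter less than $0.58$. By Jensen's inequality, $\int H^2(1+k)^{-2}dk\ge1/50$. Since $M=2\pi^2\int f_Q^2$, the second bound follows.

For the last bound, put $\sigma=iM$ and $q(p)=\int r\sin pr\,d\nu$. Then $H(k)=k-\int_0^k(k-p)q(p)\,dp$. Therefore
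\[
\mathcal I:=2(1+\sigma)\int_0^1(1-k)^\sigma G'\,dk=K(0)-\int_0^1q(p)K(p)\,dp,
\]
where
\[
K(p)=2(1+\sigma)\int_p^1(1-k)^\sigma\Big(1-\frac{1+p}{(1+k)^2}\Big)dk .
\]
Let $y=1-p$. Expansion in powers of $1-k$ gives
\[
K(p)=y^{1+\sigma}\kappa(y),\qquad\kappa(y)=1-\sum_{n\ge1}d_n\Big(\frac y2\Big)^n,\qquad d_n=\frac{\sigma(1+\sigma)}{(n+\sigma)(n+1+\sigma)} .
\]
Integrating by parts before expanding, we also find
\[
K(0)=\sum_{j\ge2}\frac{j(j-1)2^{-j}}{j+iM}.
\]

The modulus $k_0=|K(0)|$ decreases with $M$, because
\[
\re\frac1{(j+iM)(l-iM)}=\frac1{j+l}\Big(\frac j{j^2+M^2}+\frac l{l^2+M^2}\Big).
\]
At $M=2.693$, the terms with $j\le12$ give $\re K(0)>0.613$ and $-\im K(0)>0.444$, and the other terms have the same signs. Hence $k_0\ge0.756$.

The numbers $|d_n|$ increase with $M$ and decrease with $n$. For $n=2,3,4,5$ they are at most $0.573$, $0.399$, $0.283$ and $0.208$. So $\sum(n-1)2^{-n}|d_n|\le0.37$. With $l(y)=1-y+yK(0)$, we obtain
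\[
|\kappa-l|\le0.37\,y(1-y),\qquad\|\kappa-l\|_{L^2(y\,dy)}\le0.37/\sqrt{60}<0.048 .
\]
Let $\alpha=\arg K(0)$. Using $2(\re z)^2=|z|^2+\re z^2$ and evaluating beta integrals, we get $\|\re(e^{-i\alpha}y^\sigma l)\|^2_{L^2(y\,dy)}\le\mathsf B$, where
\begin{align*}
2\mathsf B={}&\frac1{12}+\frac{k_0}6+\frac{k_0^2}4+\frac{k_0^2}{|4+2\sigma|}+\frac{2k_0}{|3+2\sigma||4+2\sigma|}\\
&+\frac2{|2+2\sigma||3+2\sigma||4+2\sigma|}.
\end{align*}
For every $r$ we have $\int_0^1(1-p)\sin^2(pr)\,dp\le\frac14$. The Cauchy--Schwarz inequality and $\int r\,d\nu\le M$ now give
\[
\re(e^{-i\alpha}\mathcal I)\ge k_0-\tfrac M2\big(\sqrt{\mathsf B}+0.048\big).
\]

For fixed $k_0$, the product $M^2\mathsf B$ increases with $M$; to see this, group the last term of $2\mathsf B$ with $\frac1{12}$. For fixed $M$, the ratio $\mathsf B/k_0^2$ decreases with $k_0$. So it suffices to take $M=2.693$ and $k_0=0.756$. There $\mathsf B<0.2413$, and the subtracted term is less than $0.727$. Thus $|\mathcal I|\ge0.029$, while $2|1+\sigma|<5.75$.
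\end{proof}

\section{Construction and Properties of $P_w$}\label{s5}

\subsection{Outgoing profiles}

We first allow a complex correction of the frequency, as for the self-similar profiles of NLS \cite{SS}. Use Lemma \ref{res} with $z=0$, $\sigma=\delta$ and $P=Z=P^0$. Put $y=\cR g$ and $\mu=-\ell g$, and solve
\[
g=\cF_w(P^0)+J\big(N(P^0+y)-N(P^0)-N'(P^0)y\big)-\mu y
\]
by contraction in $X^\delta$. This gives holomorphic negligible functions $y\in X^\delta$ and $\mu$ such that $P^1=P^0+y$ satisfies
\begin{equation}\label{P1}
\cF_w(P^1)=\mu P^1 .
\end{equation}
By this equation, $\Lambda y$ is negligible in $\dot H^\delta\cap\dot H^1$.

\subsection{The flux}

\begin{prop}\label{flux}
On a strip we have $|\mu(w)|\asymp|we^{-2\pi w}|$. Moreover $\mu<0$ for real $w$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to ordinary differential equations.} Let $b=1/\re w$ and $(p_1,p_2)=S_bP^1$. Put $\mathsf V=|x|^{-1}*(p_1p_2)$ and $\psi_j=rp_j=\int_0^\infty f_j(k)\sin kr\,dk$. Then $rDp_j=i\psi_j'-h_j$, where
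\[
h_j(r)=i\int_0^\infty kf_j(k)e^{ikr}\,dk .
\]
The $h_j$ are holomorphic in the upper half-plane. As $b\to0$ they converge uniformly to the function $h_0$ associated with $f_Q$. Moreover
\begin{equation}\label{h}
|h_j(r)|\lesssim\jp r^{-3}+b^{10}\jp r^{-1}\qquad(\im r\ge0).
\end{equation}
Indeed, for the part of $p_j$ in $\cS$, the function $kf_j$ is a rapidly decreasing symbol of order $2$ at $k=0$. For the part coming from $y$, both $kf_j$ and $(kf_j)'$ are negligible in $L^1$.

For $r>0$, equation \eqref{P1} reads
\begin{align}
i(1-br)\psi_1'+\big(bw-ib(\tfrac12+\mu)-\mathsf V\big)\psi_1&=h_1,\label{o1}\\
i(1+br)\psi_2'+\big(bw+ib(\tfrac12+\mu)-\mathsf V\big)\psi_2&=h_2.\label{o2}
\end{align}
Write $r\mathsf V=M_b+\omega$, where $M_b=M+O(b)$ is the value of $r\mathsf V$ at $r=1/b$. By Newton's theorem,
\begin{equation}\label{o3}
\omega''=-4\pi\psi_1\psi_2/r,\qquad\omega(1/b)=0,\qquad\omega'(+\infty)=0 .
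\end{equation}
Also $|\psi_2(1/b)|\lesssim b^2$. By Hardy's inequality, $|\omega|\lesssim b^3+b^{10}r^{2\delta}$ for $r\ge1/b$.

\emph{Step 2: analytic continuation.} We regard the $h_j$ as given. Fix $R$ large, and let $b$ be small. Consider the sector $\mathcal O$ with vertex $1/b$ defined by
\[
1-br=\rho e^{-ib\eta},\qquad\rho\ge0,\quad R\le\eta\le\pi/b .
\]
The ray $\eta=\pi/b$ is the half-line $[1/b,\infty)$. As $b\to0$, a ray with fixed $\eta$ tends to the line $\im r=\eta$. We have $|r|\asymp\eta+|1-\rho|/b$, and $|r|$ increases with $\eta$.

Let $U$ be continuous on $\mathcal O$ and holomorphic inside, with
\[
\|U\|=\sup|r|^{4/3}\jp\rho^{-2/3}|U|\le1 .
\]
Solve \eqref{o1} and \eqref{o2} along the rays, with $\mathsf V=M_b/r+U$. We require that $\psi_1$ be bounded at the vertex, and that $\psi_2$ take its true value there. With $\xi=1+br$, the homogeneous solutions are
\[
E_1=(1-br)^{-iw-\frac12-\mu}e^{-i\int\frac{\mathsf V\,dr}{1-br}},\qquad E_2=\xi^{\,iw-\frac12-\mu}e^{-i\int\frac{\mathsf V\,dr}{\xi}} .
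\]

The integral $\int|U||dr|/|\xi|$ is bounded on rays. The integral $\int|U||dr|/\rho$ is bounded on rays in $\rho\ge\frac12$ and on arcs in $\rho\ge1$. For $\rho\le\frac12$ we have $|U|\lesssim b^{4/3}$. The Coulomb term integrates to a logarithm, and $\im M_b=O(b)$. Finally, $\arg\xi$ is nondecreasing along each ray. Put $\alpha_{1,2}=\frac12\mp\im w+\re\mu$, and normalize $E_1$ suitably. Then, for $\rho'\le\rho$ on one ray,
\[
\Big|\frac{E_1(r)}{E_1(r')}\Big|\lesssim\Big(\frac{\rho'}\rho\Big)^{2/5},\qquad\Big|\frac{E_2(r)}{E_2(r')}\Big|\lesssim\Big|\frac{\xi'}{\xi}\Big|^{\alpha_2},
\]
and
\begin{equation}\label{E1}
|E_1|\asymp e^{-\eta}\rho^{-\alpha_1}\qquad(\rho\ge1).
\end{equation}

Variation of constants and \eqref{h} give
\[
|\psi_1|\lesssim\eta^{-2}\jp\rho^{-2/5},\qquad|\psi_2|\lesssim\eta^{-2}|\xi|^{-\alpha_2}\lesssim\eta^{-2}|r|^{3/5}\jp\rho^{-1},
\]
where we used $|\xi|\gtrsim b$. Now solve \eqref{o3}. On the real half-line, $|\omega'|\lesssim b^3\jp\rho^{-4/5}$ and $|\omega|\lesssim b^2\jp\rho^{1/5}$. Integrating twice along arcs, where $|dr|=\rho\,d\eta$, we obtain
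\[
|\omega|\lesssim\eta^{-2}|r|^{-2/5}\jp\rho^{3/5}+b^2\jp\rho^{1/5}.
\]
So $\|\omega/r\|\lesssim R^{-2}$.

If $U$ changes by $\tilde U$, the changes of the $\psi_j$ solve the same equations with sources $\tilde U\psi_j$. They obey the same bounds multiplied by $\|\tilde U\|$. Hence $U\mapsto\omega/r$ is a contraction. It restricts to a contraction on $[1/b,\infty)$, where the true solution is a fixed point. Thus the true $\psi_1$, $\psi_2$ and $\omega$ extend to $\mathcal O$ with the above bounds.

\emph{Step 3: the tail.} Along each ray, $\psi_1/E_1$ tends to
\[
c=\int\frac{h_1\,dr}{i(1-br)E_1},
\]
the integral being taken over the whole ray. By Cauchy's theorem, $c$ does not depend on the ray. On the ray $\eta=2R$, \eqref{h} and \eqref{E1} give $|c|\lesssim1$. On the same ray,
\begin{equation}\label{left}
\begin{aligned}
|\psi_1|+|\psi_2|&\lesssim|r|^{-2}+b^2&&(\rho\le1),\\
|\psi_1|&\lesssim|c|+|r|^{-2}+b^2&&(1\le\rho\le2).
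\end{aligned}
\end{equation}

\emph{Step 4: $|c|\gtrsim1$.} Suppose that $c\to0$ along a sequence with $\re w\to\infty$. By Montel's theorem we may pass to limits that are bounded and holomorphic on $\im r>R$. The limits of $\psi_1$ and $\psi_2$ both solve
\[
i\psi'+(1-M/r-U)\psi=h_0,\qquad U=\omega/r,\quad|\omega|\lesssim|r|^{-1/3}.
\]
Both tend to zero as $\re r\to+\infty$ on $\im r=2R$, and no nonzero homogeneous solution does. So they coincide; call the limit $\psi$. By \eqref{left}, $\psi=O(|r|^{-2})$ at \emph{both} ends of this line. Since $\omega''=-4\pi\psi^2/r$, also $\omega=O(|r|^{-3})$ there. Hence
\[
\psi=\int_0^\infty\phi(k)e^{ikr}\,dk,\qquad\omega=\int_0^\infty\hat\omega(k)e^{ikr}\,dk,
\]
with continuous $\phi$ and $\hat\omega$ that vanish at $0$.

Let $I$ denote integration from $0$, and let $\star$ denote convolution on the half-line. Division by $r$ corresponds to $-iI$. With $G$ from Lemma \ref{stokes}, the equations become
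\[
(1-k)\phi+iMI\phi=iaG+\Xi,\qquad\Xi'=-i\,\hat\omega\star\phi,\qquad|\hat\omega|=4\pi k^{-2}|I(\phi\star\phi)|,
\]
with $\Xi(0)=0$. Solving the first equation, we find
\begin{equation}\label{volt}
(1-k)^{1-iM}\phi(k)=\int_0^k(1-p)^{-iM}\big(iaG'+\Xi'\big)\,dp,\qquad0\le k<1 .
\end{equation}

We claim that $|\phi(k)|\le1.01\,ak^2/(1-k^2)$ on $[0,1)$. By Gronwall's lemma, $\phi=O(k^2)$ and $\Xi'=O(k^3)$, so the claim holds near $0$. Suppose it holds on $[0,k]$. If $k_1+k_2+k_3\le k$, then
\[
\prod_i\frac{k_i}{1-k_i^2}\le\frac{k^3}{16},
\]
because $\prod(1-t_i)\ge8\prod t_i$ and $\prod(1+t_i)\ge2$ when $t_1+t_2+t_3=1$. Hence
\[
|\Xi'(k)|\le4\pi(1.01a)^3\,\frac{k^3}{16}\int_0^k\frac{p^2}{24}(k-p)\,dp=4\pi(1.01a)^3\,\frac{k^7}{4608}.
\]
Since $4\pi a^2\le86$, this gives
\begin{equation}\label{Xi}
\int_0^k|\Xi'|\le0.0025\,ak^8 .
\end{equation}
By \eqref{volt} and Lemma \ref{stokes}, the constant $1.01$ improves to $1.005$. The claim follows by continuity.

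Now let $k\to1$ in \eqref{volt}. The left side tends to zero because $\phi$ is continuous. So \eqref{Xi} yields
\[
\Big|\int_0^1(1-p)^{-iM}G'\,dp\Big|\le0.0025 .
\]
As $G$ is real, this contradicts Lemma \ref{stokes}.

\emph{Step 5: the mass balance.} Fix $w$. By \eqref{E1} on the ray $\eta=\pi/b$, and by the symmetry $\psi_2(w)=\overline{\psi_1(\bar w)}$, as $r\to+\infty$ we have
\[
\psi_1\sim c_1(br)^{-iw-\frac12-\mu},\qquad\psi_2\sim c_2(br)^{iw-\frac12-\mu},\qquad|c_1|,|c_2|\asymp e^{-\pi/b}.
\]
For real $w$, $c_2=\overline{c_1}$. Equation \eqref{P1} implies
\[
p_2Dp_1-p_1Dp_2=ib\big(\operatorname{div}(xp_1p_2)+2\mu p_1p_2\big).
\]
Let $\chi$ be a smooth cutoff equal to $1$ near $0$, and put $n(l)=\int\chi(x/l)p_1p_2$. The commutator $[\chi,D]$ is bounded on $L^2$, and its kernel decays like $|x-x'|^{-4}$. By Hardy's inequality it maps $\dot H^\delta$ to $\dot H^{-\delta}$. Scaling gives
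\[
ln'(l)+2\mu n(l)=O(b^{-1}l^{-1+2\delta}).
\]
Since $n(b^{-2})=M+o(1)$, the function $l^{2\mu}n(l)$ has a limit $M+o(1)$ as $l\to\infty$. Here $o(1)$ refers to $b\to0$. Hence $l^{1+2\mu}n'(l)\to-2\mu(M+o(1))$.

On the other hand, the asymptotics of $\psi_1\psi_2$ show that this limit equals $4\pi b^{-1}c_1c_2(1+o(1))$. Therefore
\[
\mu=-\Big(\frac{2\pi}M+o(1)\Big)\frac{c_1c_2}b,
\]
which proves the proposition.
\end{proof}

\subsection{Proof of Proposition \ref{profile}}

The family $Q_b$ was constructed in Section \ref{s4}. Apply Lemma \ref{res} at $z=0$ and $\sigma=\delta$, with $P=P^1$ and $Z=\pr_wP^1$. Starting from $P_{(0)}=P^1$ and $\beta_0=0$, define
\[
E_{(n)}=\cF_w(P_{(n)})-\beta_n\pr_wP_{(n)},\qquad P_{(n+1)}=P_{(n)}+\cR E_{(n)},\qquad\beta_{n+1}=\beta_n-\ell E_{(n)} .
\]
By \eqref{P1} and Proposition \ref{flux}, $E_{(0)}=\mu P^1$ has norm $\preceq|e^{-2\pi w}|$.

Let $y_n=\cR E_{(n)}$. The definition of $\cR$ and $\ell$ gives
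\begin{align*}
E_{(n+1)}={}&J\big(N(P_{(n)}+y_n)-N(P_{(n)})-N'(P^1)y_n\big)\\
&+(\ell E_{(n)})\,\pr_w(P_{(n)}-P^1)-\beta_{n+1}\pr_wy_n .
\end{align*}
By \eqref{tri} and Cauchy's estimates on shrinking strips, induction gives $\|E_{(n)}\|_{X^\delta}\preceq|e^{-2\pi w}|^{n+1}$. Take $P=P_{(12)}$ and $\beta=\beta_{12}$. Then (i) and (ii) hold, and (iv) is Lemma \ref{res}.

To compute $\beta$, take the $\Omega$-pairing of
\[
-\cF_w'(P^1)\cR P^1=P^1+(\ell P^1)\,\pr_wP^1
\]
with $e_1$. The left side is negligible by \eqref{B}. So \eqref{pair} gives $\ell P^1=(M/c_Q+o(1))w^3$, and therefore
\[
\beta=-\Big(\frac M{c_Q}+o(1)\Big)w^3\mu .
\]
Now (iii) follows from Proposition \ref{flux}. \qed

\end{document}
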